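\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\se}{\mathsf e}

\title{On the six-vertex model's conformal spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the top of the spectrum of the six-vertex transfer matrix on a cylinder of even circumference $N$, in the whole regime $-1\le\Delta<1$. We compute the correction of order $N^{-2}$ to the free energy for all densities of up arrows near $1/2$, including $1/2$ itself, and find central charge $1$. We then show that all the leading eigenvalues, with their multiplicities, are asymptotically those of the compactified free boson, and that the same holds for the XXZ and Heisenberg chains. As an application, the normalised partition function of the torus converges to that of the free boson. No assumption is made on the location of the Bethe roots.
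\end{abstract}

\section{Introduction}

\subsection{Definition of the model}

Let $N$ be even and $\mathbb T_{N,M}=(\Z/N\Z)\times(\Z/M\Z)$. A six-vertex configuration orients the edges of $\mathbb T_{N,M}$ so that two arrows enter each vertex. A vertex has weight $a$ if its arrows all point up or right, or all point down or left. It has weight $b$ in the two other cases where both lines go straight through, and weight $c$ otherwise. Summing the product of the weights over all configurations gives $Z(\mathbb T_{N,M})=\tr T_N^M$, where $T_N$ is the row-to-row transfer matrix. Keeping only the configurations with $n$ up arrows per row gives $Z^{(n)}(\mathbb T_{N,M})$. Put
\[
f_N^{(n)}:=\lim_{M\to\infty}\tfrac1{NM}\log Z^{(n)}(\mathbb T_{N,M}),\qquad
f:=\lim_{N\to\infty}\max_n f_N^{(n)},\qquad s:=\tfrac N2-n .
\]

We assume that $a,b,c>0$ and that $\Delta:=(a^2+b^2-c^2)/(2ab)$ lies in $[-1,1)$. Write $\Delta=-\cos\zeta$ with $\zeta\in[0,\pi)$, and $\alpha:=\zeta/\pi$. Up to a common factor, which plays no role, there is $\theta\in(0,\pi)$ with
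\[
a=\frac{\sin\alpha(\pi-\theta)}{\alpha},\qquad b=\frac{\sin\alpha\theta}{\alpha},\qquad c=\frac{\sin\zeta}{\alpha},
\]
the case $\alpha=0$ being read as a limit. The matrix $T_N$ commutes with the XXZ Hamiltonian
\[
H_N:=-\sum_{j\in\Z/N\Z}\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\sigma^z_j\sigma^z_{j+1}\big),
\]
which for $\Delta=-1$ is unitarily equivalent to the Heisenberg antiferromagnet. Let $e_\Delta$ be its ground state energy per site in the limit $N\to\infty$, and $v:=2c$.

\subsection{Main results for the symmetric six-vertex model}

Our starting point is a theorem of Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite[Theorem~2]{DKKMT}. For $-1\le\Delta<1$ it states that
\[
f_N^{(n)}=f-(1+o(1))\,C(\zeta)\sin\theta\,(2s/N)^2+O(1/N)
\]
provided that $s\ge C\min\{\zeta^{-2},\log^2N\}$. This is informative when $s\gg\sqrt N$. For $|\Delta|<1$ and $a\ne b$, the last section of that paper lowers the error to $O(1/(\zeta sN))$, which reaches $s\gg N^{1/3}$. The first result gives the exact asymptotics for every $s=o(N)$.

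\begin{theorem}\label{thm:free}
Let $-1\le\Delta<1$ and $0<\theta<\pi$. As $N\to\infty$ and $n/N\to1/2$,
\[
f_N^{(n)}=f+\frac{\sin\theta}{N^2}\Big(\frac\pi6-(\pi-\zeta)s^2\Big)+o\Big(\frac{1+s^2}{N^2}\Big).
\]
\end{theorem}

By \cite{Aff,BCN}, the constant $\pi/6$ means that the central charge is $1$. Theorem~\ref{thm:free} concerns the largest eigenvalue of each block of $T_N$. The second result describes all the others on the same scale. A \emph{bosonic state} is a quadruple $(s,m,\mu_+,\mu_-)$ made of two integers and two integer partitions. Its \emph{dimensions} are
\[
d_\pm:=h_\pm+|\mu_\pm|,\qquad h_\pm=h_\pm(s,m):=\frac{(m\mp(1-\alpha)s)^2}{4(1-\alpha)} .
\]

\begin{theorem}\label{thm:spectrum}
Let $-1\le\Delta<1$, $0<\theta<\pi$ and $E>0$. For $N$ large, there are a common orthonormal eigenbasis of $T_N$ and $H_N$, and an injection of the bosonic states with $d_++d_-\le E$ into this basis, with the following properties.
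\begin{enumerate}[label={\rm(\roman*)},nosep]
\item The image of $(s,m,\mu_+,\mu_-)$ has $\frac N2-s$ up arrows. Its eigenvalues are
\begin{gather*}
(-1)^m\exp\Big(Nf-\tfrac{2\pi}N\big[(d_++d_--\tfrac1{12})\sin\theta+i(d_+-d_-)\cos\theta\big]+o(\tfrac1N)\Big),\\
Ne_\Delta+\tfrac{2\pi v}N\big(d_++d_--\tfrac1{12}\big)+o(\tfrac1N).
\end{gather*}
\item For every other basis vector, the eigenvalue of $T_N$ has modulus at most $\exp\big(Nf-\frac{2\pi}N(E-\frac1{12})\sin\theta\big)$, and that of $H_N$ is at least $Ne_\Delta+\frac{2\pi v}N(E-\frac1{12})$.
\end{enumerate}
\end{theorem}

For instance, the spectral gap of $H_N$ is asymptotic to $\pi v(1-\alpha)/N$.

\begin{theorem}\label{thm:torus}
Let $-1\le\Delta<1$ and $0<\theta<\pi$. If $N,M\to\infty$ through even integers with $M/N\to r\in(0,\infty)$, then, with $q:=\exp(2\pi i\,re^{i\theta})$,
\[
e^{-NMf}Z(\mathbb T_{N,M})\longrightarrow\frac{|q|^{-1/12}}{\prod_{k\ge1}|1-q^k|^2}\sum_{s,m\in\Z}q^{h_-(s,m)}\,\bar q^{\,h_+(s,m)} .
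\]
\end{theorem}

These formulae are long-standing predictions. They were derived non-rigorously from the Bethe Ansatz in \cite{Ham,WE,ABB,KBP,KWZ,DdV}, and from the Coulomb gas in \cite{DSZ}. On the rigorous side, Kozlowski \cite{Koz} obtained expansions to all orders for the ground state and for particle-hole states when $n/N$ tends to a limit smaller than $1/2$. The quantum transfer matrix is treated at low temperature in \cite{FGK}. More recently, the height function was shown to converge to the Gaussian free field: in the plane for $-1\le\Delta\le-1/2$ in \cite{DKLM} and for $a=b=1$, $0<c\le2$ in \cite{OAI}, and in simply connected domains, for a range of $\Delta$, in \cite{ADHLM}. The last paper points to the leading eigenvalues of the first blocks as the obstacle to treating the torus. To our knowledge, Theorems~\ref{thm:free}--\ref{thm:torus} were known only at the free-fermion point $\Delta=0$. We do not obtain rates of convergence, which are expected to be logarithmic at $\Delta=-1$.

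\subsection{Transfer matrix of the six-vertex model and Baxter's equation}

Fix $\alpha_0\in(\frac12,1)$ and $\eta:=(1-\alpha_0)/100$. Unless stated otherwise, $0<\alpha\le\alpha_0$ and $0\le s\le N/2$. The positive constants $\gamma$ and $C$ may change from line to line, but depend on $\alpha_0$ only. At fixed $N$ the spectrum is continuous in $\alpha$, so our conclusions extend to $\alpha=0$. Reversing the arrows covers $s<0$.

We always write $z=x+iy$. The functions $\sh,g,\rho,u,\fp,\vartheta,K,F,\omega,\ell,\sigma,\sigma_0$ and the period $\Pi=\pi/\alpha$ are listed in Appendix~\ref{app}. Set
\[
a(z):=-i\sh(z+\tfrac{i\pi}2),\qquad b(z):=a(-z).
\]
Let $R(z)$ be the matrix on $\mathbb C^2\otimes\mathbb C^2$ with diagonal $(a(z),b(z),b(z),a(z))$ and with $c$ in the two central off-diagonal positions. For a real twist $|\varphi|\le2$, let
\[
T(z):=\tr_0\big[e^{i\varphi\sigma_0^z}R_{01}(z)\cdots R_{0N}(z)\big].
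\]
An up arrow corresponds to $\sigma^z=-1$. Then $T_N=T(z_\theta)$ for $\varphi=0$ and $z_\theta:=i(\frac\pi2-\theta)$. The $T(z)$ commute and preserve $n$ \cite{Bax}. Conjugating by $\sigma_0^x$ under the trace gives $T(z)^*=T(\bar z)$. There is therefore a common orthonormal eigenbasis, and each joint eigenvalue satisfies $\Lambda(\bar z)=\overline{\Lambda(z)}$. We rely on two published results.

\paragraph{Generic completeness \cite[Section 4]{TV}.} Replace $R_{0j}(z)$ by $R_{0j}(z-\xi_j)$. For generic $\alpha$, $\varphi$ and $\xi_j$, each block has a basis of Bethe vectors. Their eigenvalues satisfy Baxter's equation
\begin{equation}\label{eq:TQ}
(-1)^n\Lambda(z)Q(z)=e^{i\varphi}a(z)^NQ(z-i\pi)+e^{-i\varphi}b(z)^NQ(z+i\pi),
\end{equation}
with $a(z)^N$ replaced by $\prod_ja(z-\xi_j)$ and likewise for $b$. Here $Q=\prod_{k=1}^n\sh(\cdot-\lambda_k)$, and $Q(\xi_j\pm\frac{i\pi}2)\neq0$.

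Normalise the coefficients of $Q$ and pass to the limit. For all our parameters, every joint eigenvalue then satisfies \eqref{eq:TQ} for some non-zero $Q$ in the span of the $e^{(2k-n)\alpha z}$, $0\le k\le n$. Since $\overline{Q(\bar z)}$ is also a solution, we take $Q$ real. Its zeros on the cylinder $\mathbb C/i\Pi\Z$ are the \emph{roots}; there are at most $n$ of them. Evaluating at $\xi_j\pm\frac{i\pi}2$ before the limit also gives the classical fact that
\begin{equation}\label{eq:fusion}
\Lambda(z)\Lambda(z-i\pi)-a(z)^Nb(z-i\pi)^N\quad\text{vanishes to order $N$ at }z=\tfrac{i\pi}2 .
\end{equation}

\paragraph{The Yang--Yang theorem \cite{YY}.} For $\varphi=0$, the Perron--Frobenius eigenvalue of each block satisfies \eqref{eq:TQ} with $n$ real roots obeying
\begin{equation}\label{eq:BE}
N\fp(\lambda_j)-\sum_k\vartheta(\lambda_j-\lambda_k)=2\pi I_j,\qquad I_j:=j-\tfrac{n+1}2,
\end{equation}
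and depending continuously on $\Delta$. Two of them can never coincide, so $\lambda_1<\dots<\lambda_n$ as at $\Delta=0$.

\medskip
To any joint eigenvalue we attach
\[
t:=\Lambda e^{-NF},\qquad V:=\log|Q|-Nu,\qquad \fa(z):=e^{-2i\varphi}\frac{b(z)^NQ(z+i\pi)}{a(z)^NQ(z-i\pi)},
\]
together with $Y(z):=t(z)t(z-i\pi)-1$ and the signed measure $\nu:=\sum_j\delta_{\lambda_j}-N\rho(x)dx$. The function $V$ is even and $\Pi$-periodic in $y$, and its Laplacian is $2\pi\nu$. By \eqref{eq:TQ} and the appendix,
\begin{align}
\log|t(z)|&=V(z-i\pi)-V(z)+\log|1+\fa(z)|\qquad(0\le y\le\tfrac\pi2),\label{eq:t}\\
\log|\fa(z)|&=-N\omega(z)+V(z+i\pi)-V(z-i\pi),\label{eq:a}\\
1+Y(z)&=\big(1+\fa(z)\big)\big(1+\overline{\fa(\bar z+i\pi)}\big).\label{eq:Y}
\end{align}

On the line $y=\pi/2$, the weight $b$ is imaginary and $|a|^2=|b|^2+c^2$. Hence $R/|a|$ is unitary, and $T/|a|^N$ is the partial trace of a unitary over $\mathbb C^2$. Since $t$ is bounded as $x\to\pm\infty$, the maximum principle yields
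\begin{equation}\label{eq:two}
|t(z)|\le2\qquad\text{in the strip }|y|\le\tfrac\pi2,\text{ for every joint eigenvalue.}
\end{equation}

The inversion method \cite{Str,Bax} and the non-linear integral equations of \cite{KBP,KWZ,DdV} start by assuming where the zeros of $t$ and $Q$ lie. We deduce the required information from \eqref{eq:two} instead. The programme is as follows.

\begin{description}[nosep]
\item[Step 1] Use a maximum principle for $V$ to show that a large eigenvalue forces the roots to condense.
\item[Step 2] Multiply the Bethe equations of the roots lying to the right of a well-chosen line. This determines the correction of order $1/N$ up to integers. It is a version of the dilogarithm trick of \cite{KBP,DdV} that does not require locating the complex roots.
\item[Step 3] Find the multiplicities by deforming $(\alpha,\varphi)$ to the free-fermion point.
\item[Step 4] Bound the contribution of the remaining eigenvalues by exchanging the two directions of the torus, in the spirit of the modular invariance argument of \cite{HKS}.
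\end{description}

\subsection{Results for Baxter's equation}

Let $\varpi$ be the measure on the closed strip that gives mass $e^{-|x|}\cos y$ to each zero of $t$, counted with multiplicity, and has density $e^{-|x|}\log^-|t|$ on the boundary. It is finite because $\Lambda$ is a non-zero exponential polynomial. Writing $|\varpi|$ for its mass, define
\[
L:=(1+N|\varpi|)^{1/2},\qquad X:=\log(N/L),\qquad \se:=N\partial_y\log|t(iy)|\,\big|_{y=\pi/2}.
\]
For $|x|\le X+C$ we have $N\rho(x)\asymp Le^{X-|x|}$. The number $\se$ is the rescaled XXZ energy; see Section~\ref{sec:spectrum}.

\begin{theorem}[A priori bounds]\label{thm:apriori}
Every joint eigenvalue satisfies $s\le CL$, $\se\ge\gamma L^2-C$, and
\[
-N\log|t(z)|\ge(\gamma L^2-C)\cos y\qquad\text{for }z\in[-1,1]\cup i[-\tfrac\pi2,\tfrac\pi2].
\]
\end{theorem}

Call a root \emph{stray} if it lies outside $\{|x|\le X,\ |y|\le2\eta\}$. For a function $\phi$ on the cylinder, let $\|\phi\|_\infty$ be the supremum of $|\phi|$ over the roots and the strip $|y|\le3\eta$, and put
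\[
\|\phi\|:=\|\phi\|_\infty+\sum_{j\in\Z}\ \sup_{|x-j|\le1,\ |y|\le3\eta}\big(|\nabla\phi|+|\nabla^2\phi|\big).
\]

\begin{theorem}[Condensation for every eigenvalue]\label{thm:cond}
If $X\ge2$, there are at most $CL$ stray roots, and $|\langle\nu,\phi\rangle|\le CL\|\phi\|$ for every $\phi$.
\end{theorem}

From now on, $h_\pm$ stands for $h_\pm(s,m+\varphi/\pi)$.

\begin{theorem}[Quantisation]\label{thm:quant}
Consider a sequence of parameters and joint eigenvalues with $N\to\infty$ and $L=o(N)$, such that
\begin{enumerate}[label={\rm(\alph*)},nosep]
\item $t$ has no zero with $|x|\le\frac X2+3$ and $|y|\le\frac\pi2-2\eta$;
\item for some $X_0\in[\frac X8,\frac X4]$ and $D\to\infty$, no stray root has $|x-X_0|\le D$;
\item there are $n$ roots, and $Q(\lambda\pm i\pi)\ne0$ for each root $\lambda$ with $\re\lambda>0$.
\end{enumerate}
Then, for $N$ large, there are integers $m,k$ with $|m|\le CL$ and reals $|\epsilon_\pm|\le CL^2$ such that, uniformly for $|x|\le1$ and $|y|\le\frac\pi2+\frac\eta2$,
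\[
N\log\big((-1)^mt(z)\big)=\epsilon_+e^z+\epsilon_-e^{-z}+o(L^2),\qquad
\epsilon_+=-2\pi\big(h_++k-\tfrac1{24}\big)+o(L^2).
\]
If $\varphi=0$ and the roots are real, ordered and satisfy \eqref{eq:BE}, then $m=k=0$.
\end{theorem}

\paragraph{Organization}
Theorems~\ref{thm:apriori}, \ref{thm:cond} and \ref{thm:quant} are proved in Sections~\ref{sec:apriori}--\ref{sec:quant}. Theorems~\ref{thm:free}, \ref{thm:spectrum} and \ref{thm:torus} are deduced from them in Sections~\ref{sec:free}--\ref{sec:torus}. The explicit formulae are collected in the appendix.

\section{Proof of Theorem~\ref{thm:apriori}}\label{sec:apriori}

\subsection{Potentials in the strip}

The Green function of the strip $|y|<\pi/2$, and the Poisson kernel of the pair of points $x'\pm\frac{i\pi}2$, are
\[
\tfrac12\log\Big(1+\frac{2\cos y\cos y'}{\cosh(x-x')-\cos(y-y')}\Big)\quad\text{and}\quad\frac1\pi\,\frac{\cos y\,\cosh(x-x')}{\cosh^2(x-x')-\sin^2y}.
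\]
As $t$ decays at most exponentially, the Poisson--Jensen formula gives $\log|t|=U-W$. Here $U$ is the Poisson integral of $\log^+|t|$, and $W$ is the Poisson integral of $\log^-|t|$ plus the Green potential of the zeros. From the kernels one reads off
\begin{align}
W(z)&\ge\gamma|\varpi|\cos y&&(|x|\le1),\label{eq:W1}\\
W(z)&\le Ce^{|x|}\int\Big(1+\log^+\frac1{|z-w|}\Big)\varpi(dw)&&(|y|\le1),\label{eq:W2}\\
\iint_{|x-\xi|\le1}W&\le Ce^{|\xi|}|\varpi|&&(\xi\in\R).\label{eq:W3}
\end{align}
Note that $e^{|x|}|\varpi|\le Le^{|x|-X}$.

\subsection{A maximum principle for $V$}

For $S\ge1$, say that $V$ is \emph{$S$-flat} if for each $|\xi|\le\log(N/S)$ there is a constant $v_\xi$ with
\[
\iint_{|x-\xi|\le10,\ |y|\le10}|V-v_\xi|\le CS .
\]

\begin{lemma}\label{lem:flat}
If $X\ge1$, then $s\le CL$ and $V$ is $L$-flat.
\end{lemma}

\begin{proof}
By \eqref{eq:t}, \eqref{eq:a} and the symmetry in $y$, for $|y|\le2\eta$,
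\begin{equation}\label{eq:jump0}
V(z)\le\max_\pm V(z\pm i\pi)+W(z)+\log\big(1+e^{-N\omega(x+i|y|)}\big).
\end{equation}
Choose $y_0\in[\eta,2\eta]$ and $X'\in[X+1,X+2]$, by averaging, so that the $\varpi$-integrals of $\log^+(1/|y_0-|\im w||)$ and of $\log^+(1/|X'-|\re w||)$ are at most $C|\varpi|$. Let $\mathcal R:=\{|x|<X',\ |y|<y_0\}$. By \eqref{eq:W2} and \eqref{eq:omega},
\begin{equation}\label{eq:jump}
V(z)\le\max_\pm V(z\pm i\pi)+CLe^{|x|-X}\qquad\text{on }\partial\mathcal R.
\end{equation}

We build a barrier that absorbs the last term. For $|y|\le2\eta$, the function
\[
D_\pm(z):=g(z\pm i\pi)-g(z)=\tfrac12\log\Big(1+\frac{\sin\zeta\,\sin(\zeta\pm2\alpha y)}{\sinh^2\alpha x+\sin^2\alpha y}\Big)
\]
is positive, at most $Cx^{-2}$, and at least $\gamma$ when $|x|\le3$. Fix $|\xi|\le X$ and define two measures on $[-X,X]$ by
\[
\varsigma_1:=C_1Le^{|x|-X}dx,\qquad \varsigma_2:=C_2|x-\xi|^{-2}\,\mathbf 1_{|x-\xi|\ge4C_2}\,dx .
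\]
The mass of $\varsigma_2$ is at most $1/2$. Take $C_1$ so large that, on $\partial\mathcal R$, $D_\pm*\varsigma_1$ exceeds the last term of \eqref{eq:jump}. Take $C_2$ so large that $D_\pm*\varsigma_2(z)\ge D_\pm(z-\xi)$ for $z\in\partial\mathcal R$ with $|x-\xi|\ge4C_2+3$. For $A\ge0$ put
\[
\varsigma:=N\rho\,\mathbf 1_{|x|>X}\,dx+\varsigma_1+AL(\varsigma_2-\delta_\xi),\qquad\Psi:=V+g*\varsigma .
\]
Then $\Psi$ differs from $\log|Q|$ by the potential of a measure on $[-X,X]$, so it is subharmonic on the cylinder outside $\mathcal R$. Moreover $\Psi\le\alpha(\varsigma(\R)-s)|x|+O(1)$ as $|x|\to\infty$.

Suppose that $\varsigma(\R)<s$. The maximum of $\Psi$ outside $\mathcal R$ is then attained at some $z_1=x_1+iy_1\in\partial\mathcal R$. Let $z_2=z_1\pm i\pi$ realise the maximum in \eqref{eq:jump}. It lies outside $\mathcal R$, so
\[
0\ge\Psi(z_2)-\Psi(z_1)>AL\big(D_\pm*\varsigma_2(z_1)-D_\pm(z_1-\xi)\big).
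\]
For $A=0$ this is absurd, which proves $s\le CL$. Now fix a constant $A$ large enough that $\varsigma(\R)<0$. The display gives $|x_1-\xi|\le4C_2+3$.

The positive part of $\varsigma$ has mass and density at most $CL$. Thus $g*\varsigma$ varies by at most $CL$ between points outside $\mathcal R$ at bounded distance from $z_1$, and $V\le V(z_1)+CL$ at such points. By \eqref{eq:jump0}, $V\le V(z_1)+CL+W$ at the points of $\mathcal R$ at bounded distance from $z_1$. By \eqref{eq:W2}, the integral of $W$ over any segment of such points is at most $CL$.

Consider the rectangle $|x-\xi|<4C_2+20$, $0<y<\min(\Pi,20)$, in which $V$ is subharmonic. It contains $z_2$ or $\bar z_2$ at distance at least $\eta$ from its boundary, and $V(z_2)\ge V(z_1)-CL$ by \eqref{eq:jump}. Write $V-V(z_1)$ as the Poisson integral of its positive boundary part minus a non-negative superharmonic function. Both terms are at most $CL$ at that point. Hence both have area integral at most $CL$ on the part $|x-\xi|\le10$ of the rectangle. Evenness and periodicity in $y$ finish the proof.
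\end{proof}

\begin{lemma}\label{lem:small}
Assume that $V$ is $S$-flat, and let $|x|\le\log(N/S)$.
\begin{enumerate}[label={\rm(\roman*)},nosep]
\item For $|y-\frac\pi2|\le2\eta$, $\ |Y(z)|\le\exp(CS-\gamma N\rho(x))$.
\item Suppose that $N\rho(x)\ge CS$, and that every root with $|\re\lambda-x|\le1$ has $|\im\lambda|\le2\eta$. Then $|\fa(z)|\le\exp(-\gamma yN\rho(x))$ for $0\le y\le\frac\pi2$. For $|y|\le2\eta$ we have $\fa=e^{i\Theta}$, with $\Theta$ holomorphic, real on $\R$, and $\Theta'(z)=2\pi N\rho(z)+O(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the disc of radius $\eta$ around $z$, equations \eqref{eq:a}, \eqref{eq:Y} and \eqref{eq:omega} give $\log|Y|\le-\gamma N\rho(x)+B$, where $B\ge0$ has integral at most $CS$. Since $\log|Y|$ is subharmonic, (i) follows.

In (ii), $\fa$ has no pole nearby in $0\le y\le\frac\pi2+\eta$. The same argument then bounds $|\fa|$ for $2\eta\le y\le\frac\pi2$. For $|y|\le2\eta$, the function $V$ is harmonic near $z\pm i\pi$, so its gradient there is $O(S)$. The remaining claims follow from \eqref{eq:a} and \eqref{eq:omega}.
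\end{proof}

\subsection{Conclusion}

On the boundary of the strip, $|t|^2=1+Y$ and $|t|\le2$. Lemmata~\ref{lem:flat} and \ref{lem:small}(i) therefore give
\begin{equation}\label{eq:plus}
\int e^{-|x|}\log^+|t(x+\tfrac{i\pi}2)|\,dx\le CL/N .
\end{equation}
If $X<1$, both \eqref{eq:plus} and $s\le CL$ are trivial. In a fixed disc around $\frac{i\pi}2$ we have $|Y|\le C^N$, so \eqref{eq:fusion} and the Schwarz lemma give $|Y(x+\frac{i\pi}2)|\le(C|x|)^N$ for small $x$. Together with \eqref{eq:plus}, this shows that $U(z)\le CL\cos y/N$ on $[-1,1]\cup i[-\frac\pi2,\frac\pi2]$. By \eqref{eq:W1},
\[
-N\log|t(z)|\ge\big(\gamma(L^2-1)-CL\big)\cos y
\]
there, which is the bound claimed. Since $|t(\frac{i\pi}2)|=1$, the bound on $\se$ follows by letting $y\to\pi/2$.\qed

\medskip
For later use, \eqref{eq:W3} and \eqref{eq:plus} imply
\begin{equation}\label{eq:L1}
\iint_{|x-\xi|\le1,\ |y|\le\pi/2}\big|\log|t|\big|\le CL^2e^{|\xi|}/N=CLe^{|\xi|-X}.
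\end{equation}

\section{Proof of Theorem~\ref{thm:cond}}\label{sec:cond}

We first show that
\begin{equation}\label{eq:sum}
\int_\eta^{2\eta}\!\!\int_{-X}^X|V(z-i\pi)-V(z)|\,dx\,dy\le CL .
\end{equation}
By \eqref{eq:t} and \eqref{eq:L1}, it suffices to bound the integral of $|\log|1+\fa||$. Consider the box $|x-\xi|\le1$, $\eta\le y\le2\eta$. As $V$ is flat, and subharmonic near this box and near its translate by $-i\pi$, the $L^2$ norm of $V-v_\xi$ on both is at most $CL$. By \eqref{eq:two} and \eqref{eq:W2}, the same holds for $\log|t|$ on the box, and hence for $\log|1+\fa|$. By \eqref{eq:a} and Markov's inequality, $|\fa|\le e^{-\gamma N\rho(\xi)}$ outside a subset of area at most $Ce^{|\xi|-X}$. By Cauchy--Schwarz, the box contributes at most $CLe^{(|\xi|-X)/2}$. Summing over boxes gives \eqref{eq:sum}.

Let $\chi_j(x)=\chi_0(x-j)$ be a smooth partition of unity with $\chi_0$ supported in $[-1,1]$. Let $\chi$ be a sum of consecutive $\chi_j$ with $|j|\le X-1$, and $\chi_*$ the largest such sum. For $|y|\le\Pi/2$, let $\tau(y)$ be the average over $y_0\in[\eta,2\eta]$ of
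\[
\big(y_1-\max(|y|,y_0)\big)_+,\qquad y_1:=\dist(\pi-y_0,\Pi\Z),
\]
normalised by $\tau(0)=1$. Then $0\le\tau\le1$, and $\tau\le1-\gamma$ for $|y|\ge2\eta$. We have
\[
2\pi\langle\nu,\chi\tau\rangle=\iint V\chi''\tau+\iint V\chi\tau''=O(L).
\]
Indeed, $\chi''$ is the sum of two bumps of mean zero, so flatness bounds the first integral. The second is bounded by \eqref{eq:sum}, because $V(x+iy_1)=V(x+iy_0-i\pi)$. In particular,
\[
\sum_j\big(1-(\chi_*\tau)(\lambda_j)\big)\le n-N\!\int\chi_*\rho+CL\le CL .
\]
This bounds the number of stray roots, and also gives $\langle\nu,\chi\rangle=O(L)$ for every $\chi$ as above.

Let $\kappa(y)$ be a smooth cutoff equal to $1$ for $|y|\le2\eta$ and to $0$ for $|y|\ge3\eta$. Replacing $\phi$ by $\chi_*\kappa\phi$ changes $\langle\nu,\phi\rangle$ by $O(L\|\phi\|_\infty)$. Write
\[
\chi_*\kappa\phi=\sum_j\chi_j\kappa\,(\phi-\phi(j))+\sum_j\phi(j)\chi_j\kappa .
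\]
The first sum contributes $O(L\|\phi\|)$, since $2\pi\nu$ is the Laplacian of $V$ and $V$ is flat. So does the second, by summation by parts and $\langle\nu,\chi\kappa\rangle=O(L)$.\qed

\section{Proof of Theorem~\ref{thm:quant}}\label{sec:quant}

\subsection{Expansion of $t$}

For $|x|\le\frac X2+3$ and $|y-\frac\pi2|\le2\eta$, Lemma~\ref{lem:small}(i) gives $|Y|\le e^{-\gamma\sqrt N}$. With (a), this shows that $t$ has no zero for $|x|\le\frac X2+3$, $|y|\le\frac\pi2+2\eta$. Let $\psi=\log(\pm t)$, with the sign and branch that make $\psi$ real on $\R$. The sum $\psi(z)+\psi(z-i\pi)$ is real on $y=\frac\pi2$, so
\[
\psi(z)+\psi(z-i\pi)=\log(1+Y(z))=O(e^{-\gamma\sqrt N})\qquad(|y-\tfrac\pi2|\le2\eta).
\]
This extends \eqref{eq:L1} to the wider strip. By harmonicity, $|\psi(z)|\le CL^2e^{|x|}/N$ for $|x|\le\frac X2$ and $|y|\le\frac\pi2+\eta$.

Apply Cauchy's formula with the kernel $1/\sinh(w-z)$ on a rectangle of height $\pi$ with vertical sides at $\pm X/2$, shifted vertically by $\pm\eta$. The horizontal sides cancel up to $O(Xe^{-\gamma\sqrt N})$. On the vertical sides, expand the kernel to first order in $e^{\mp(w-z)}$. We get
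\begin{equation}\label{eq:psi}
N\psi(z)=\epsilon_+e^z+\epsilon_-e^{-z}+O(L^2e^{3|x|-X})\qquad(|x|\le\tfrac X2-1,\ |y|\le\tfrac\pi2+\tfrac\eta2),
\end{equation}
where $\epsilon_\pm:=\frac N\pi\int_{-\pi/2}^{\pi/2}e^{\mp w}\psi(w)\,dy'$, with $w=\pm\frac X2+iy'$. These numbers are real and $O(L^2)$. It remains to compute $\epsilon_+$ and the sign.

\subsection{The roots near the line $x=X_0$}

We may assume that $D\le X/16$. Lemma~\ref{lem:small}(ii) then applies for $|x-X_0|\le D-1$. A root in this window has $\fa=-1$, so it is real. As $t\ne0$ there, the roots in the window are simple and are exactly the points where $\Theta\in\pi+2\pi\Z$. Move $X_0$ by $o(1)$ so that $\fa(X_0)=1$, and normalise $\Theta(X_0)=0$.

Let $\nu_+$ and $\nu_-$ be the parts of $\nu$ to the right and to the left of $X_0$, and $m_\pm$ their total masses. Let $n_+$ be the number of roots to the right, and $P:=N\int_{X_0}^\infty\rho$. Thus
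\[
m_+=n_+-P,\qquad m_++m_-=-s .
\]

\begin{lemma}\label{lem:cut}
We have $|m_\pm|\le CL$ and
\begin{align*}
\beta&:=\tfrac12\langle\nu,\sigma(X_0-\cdot)\rangle=\zeta(m_--m_+)+o(L),\\
B&:=\iint\sigma(\lambda-\mu)\,\nu_+(d\lambda)\,\nu_-(d\mu)=2\zeta m_+m_-+o(L^2).
\end{align*}
\end{lemma}

\begin{proof}
Put $v_N(x):=L^{-1}\langle\nu,K(X_0+x-\cdot)\rangle$. By Theorem~\ref{thm:cond}, $v_N$ and $v_N'$ are bounded for $|x|\le D-2$. Along a subsequence, $\alpha$ converges and $v_N$ converges locally uniformly to a bounded function $v_\infty$. By \eqref{eq:cBE}, $\Theta'=2\pi(N\rho-Lv_N(\cdot-X_0))$. Hence the distribution function of $\nu/L$, normalised to vanish at $X_0$, is
\[
w_N(x)=L^{-1}\operatorname{saw}\Big(\frac{\Theta(X_0+x)}{2\pi}\Big)-\int_0^xv_N,\qquad\operatorname{saw}(y):=\lfloor y+\tfrac12\rfloor-y .
\]
The first term tends weakly to $0$, because $\Theta'\sim2\pi N\rho\to\infty$. So $\nu/L$, seen from $X_0$, converges to $-v_\infty\,dx$ as a distribution. By Theorem~\ref{thm:cond} and \eqref{eq:decay}, the region $|x-X_0|>r$ contributes $O(r^{-2})$ to $v_N$ when a smooth cutoff is used. Therefore $v_\infty+K*v_\infty=0$. Since $1+\widehat K$ does not vanish, Wiener's lemma gives $v_\infty=0$.

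Thus $w_N$ is locally bounded and tends weakly to $0$. Integrating by parts, $\langle\nu_\pm,\phi\rangle=o(L)$ uniformly over $C^2$-bounded $\phi$ supported within a fixed distance of $X_0$. Combining this with Theorem~\ref{thm:cond} gives two conclusions. First, $|\langle\nu_\pm,\phi\rangle|\le CL\|\phi\|$ for $N$ large, and in particular $|m_\pm|\le CL$. Second, $\langle\nu_\pm,\phi\rangle=o(L)$ uniformly over all $\phi$ with
\[
|\nabla^j\phi|\le C(1+|x-X_0|)^{-1-j},\qquad j\le2,
\]
on the relevant half of the strip $|y|\le3\eta$ and at the roots on that side. By \eqref{eq:decay} and (b), the second conclusion applies to $\sigma(\pm(\cdot-X_0))-2\zeta$, which gives $\beta$. By the first conclusion it also applies to $\lambda\mapsto L^{-1}\langle\nu_-,\sigma(\lambda-\cdot)-2\zeta\rangle$, which gives $B$.
\end{proof}

\subsection{A sum rule}

For $x>0$ we have $\fa(x)=e^{iA(x)}$ away from the real parts of the roots, where
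\[
A(x):=-2\varphi-N\sigma_0(x)+\sum_j\sigma(x-\lambda_j).
\]
Since $\fa(X_0)=1$, we may define an integer $m$ by $A(X_0)=2\pi(m-s-2n_+)$. By \eqref{eq:TQ}, the argument of $\Lambda(X_0)$ is $\pi n-\frac{\pi N}2-\frac12A(X_0)$, so the sign in the definition of $\psi$ is $(-1)^m$. By \eqref{eq:cBE2}, $A(X_0)=-2\varphi-4\pi P+2\beta$, that is,
\begin{equation}\label{eq:beta}
\beta=\varphi+\pi(m-s)-2\pi m_+ .
\end{equation}
Comparing with Lemma~\ref{lem:cut}, we obtain
\begin{equation}\label{eq:mplus}
m_+=\frac{m+\varphi/\pi}{2(1-\alpha)}-\frac s2+o(L).
\end{equation}
In particular $|m|\le CL$.

By (c), $\fa(\lambda_j)=-1$ for each of the $n_+$ roots on the right. In the product of these equations, the factors involving two roots on the right cancel in pairs, and the diagonal factors give $(-1)^{n_+}$. Hence
\[
\mathcal I:=\sum_{\re\lambda_j>X_0}\Big[-2\varphi-N\sigma_0(\lambda_j)+\sum_{\re\lambda_k<X_0}\sigma(\lambda_j-\lambda_k)\Big]\ \in\ 2\pi\Z .
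\]

We now evaluate $\mathcal I$ in a second way. Below, $z=X_0+iy$. Let $\re\mu<X_0<\re\lambda$. Apply the residue theorem to $\rho\,\ell(\lambda-\cdot)$ and $\rho\,\ell(\cdot-\mu)$, in the half-strips $|\im|\le\pi$ to the left and to the right of $X_0$ respectively. As $\rho(\cdot\pm i\pi)=-\rho$, and $\rho$ has residues $\pm1/(2\pi i)$ at $\pm i\pi/2$, we find
\begin{align*}
\int_{-\infty}^{X_0}\rho(x)\sigma(\lambda-x)\,dx-\sigma_0(\lambda)&=\int_{-\pi}^\pi\rho(z)\ell(\lambda-z)\,dy,\\
\int_{X_0}^\infty\rho(x)\sigma(x-\mu)\,dx&=\int_{-\pi}^\pi\rho(z)\ell(z-\mu)\,dy .
\end{align*}
In $\mathcal I$, write the counting measure of the roots as $N\rho\,dx+\nu$ and expand. Leaving aside the term $-2\varphi n_+$, the terms free of $\nu$ add up to $-2\pi P^2$, by \eqref{eq:cBE2} and the oddness of $\sigma$. The terms linear in $\nu$ are given by the two formulae above. Thus
\begin{equation}\label{eq:I}
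\mathcal I=-2\varphi n_+-2\pi P^2+N\int_{-\pi}^\pi\rho(z)\Phi(z)\,dy+B,
\end{equation}
where $\Phi(z):=\langle\nu_+,\ell(\cdot-z)\rangle+\langle\nu_-,\ell(z-\cdot)\rangle$. To define $\Phi$, represent the roots in $|\im|\le\Pi/2$, splitting those on the boundary into two halves. Then $\Phi(\bar z)=\overline{\Phi(z)}$.

The function $\Phi$ is continuous on the segment. Away from $y=0$ it extends holomorphically, with real part $V$ up to a constant. So \eqref{eq:t} determines $\Phi(z)-\Phi(z-i\pi)$ up to an imaginary constant. Since $\Phi(X_0+i\pi)-\Phi(X_0-i\pi)=2i\beta$, letting $y\downarrow0$ identifies the constant:
\[
\Phi(z)-\Phi(z-i\pi)=i\beta+\log(1+\fa(z))-\psi(z)\qquad(0\le y\le\tfrac\pi2).
\]
Using the antiperiodicity of $\rho$ once more,
\[
N\int_{-\pi}^\pi\rho\,\Phi\,dy=2N\re\int_0^{\pi/2}\rho(z)\big[i\beta+\log(1+\fa(z))-\psi(z)\big]dy .
\]
The three terms are computed as follows.
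\begin{itemize}[nosep]
\item The first equals $2\beta P$, by Cauchy's theorem and because $\rho$ is imaginary on $\R+\frac{i\pi}2$.
\item In the second, substitute $y=y'/(2\pi N\rho(X_0))$. By Lemma~\ref{lem:small}(ii) and dominated convergence, it tends to $\frac1\pi\int_0^\infty\log(1+e^{-y'})\,dy'=\frac\pi{12}$.
\item The third is $-\epsilon_++o(L^2)$, by \eqref{eq:psi} and $\rho(z)=\pi^{-1}e^{-z}(1+O(e^{-2X_0}))$.
\end{itemize}
Insert these values in \eqref{eq:I}, and use $P=n_+-m_+$ and \eqref{eq:beta}. With the integer $k:=\frac{\mathcal I}{2\pi}-n_+(m-s-n_+)$, the result is
\[
\epsilon_+=\tfrac\pi{12}-2\pi k-2\beta m_+-2\pi m_+^2+B+o(L^2)=\tfrac\pi{12}-2\pi k-2(\pi-\zeta)m_+^2+o(L^2),
\]
where the last step is Lemma~\ref{lem:cut}. By \eqref{eq:mplus}, $(1-\alpha)m_+^2=h_++o(L^2)$. This is the formula claimed.

Finally, assume \eqref{eq:BE} and $\varphi=0$. With $\sigma(0)=\sgn(0)=0$,
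\[
A(x)=\Big[N\fp(x)-\sum_j\vartheta(x-\lambda_j)\Big]-\pi N+\pi\sum_j\sgn(x-\lambda_j).
\]
At $X_0$ the bracket is halfway between its values at the two neighbouring roots, so it equals $\pi(n-2n_+)$. Thus $A(X_0)=-2\pi(s+2n_+)$, and $m=0$. Also $A(\lambda_j)=4\pi I_j-\pi N$ for $\lambda_j>0$. Summing over $j>n-n_+$ gives $\mathcal I=-2\pi n_+(s+n_+)$, and $k=0$.\qed

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

Consider the Perron--Frobenius eigenvalue for $\varphi=0$, and put $S:=1+s=o(N)$. We check the assumptions of Theorem~\ref{thm:quant}. Let
\[
w(x):=\tfrac12\sum_j\sgn(x-\lambda_j)-N\int_0^x\rho .
\]
This function decreases between the roots, and tends to $\mp s/2$ at $\pm\infty$. By \eqref{eq:BE} and \eqref{eq:cBE},
\begin{equation}\label{eq:w}
w(\lambda_j\pm0)=\pm\tfrac12-K*w(\lambda_j).
\end{equation}

We claim that $w_*:=\sup|w|\le CS$. If $w_*>s/2$, then up to a reflection $w_*=w(\lambda_j+0)$ for some $j$. For $\alpha\ge\frac14$ the claim follows from \eqref{eq:w} and $\|K\|_1=|1-2\alpha|$. For $\alpha<\frac14$ we have $K>0$, and \eqref{eq:w} gives $K*(w_*+w)(\lambda_j)\le\frac12$. As $|K'|\le CK$, we get $K*(w_*+w)\le C$ on $J:=(\lambda_j-1,\lambda_j)$. For $x\in J$, let $\lambda$ be the first root to the right of $x$. Then
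\[
w(x)\ge w(\lambda-0)=-\tfrac12-K*w(\lambda)\ge-C .
\]
So $\frac12\ge K*(w_*+w)(\lambda_j)\ge\gamma(w_*-C)$, and the claim holds.

Since $\nu=dw$, an integration by parts gives $|\nabla V|\le CS(1+1/\dist(y,\Pi\Z))$. Hence $V$ is $S$-flat, and both parts of Lemma~\ref{lem:small} apply for $|x|\le X_S:=\log(N/S)-C$. In this range $|\fa|<1$ for $0<y\le\frac\pi2$. On the real axis, $\Theta$ is increasing, every unit interval contains a root, and the $I_j$ are consecutive. Increasing $C$ if needed, every real zero of $1+\fa$ in this range is therefore simple and is a root. It follows that $t$ has no zero in the rectangle $|x|\le X_S$, $|y|\le\frac\pi2$.

On the horizontal sides of this rectangle, $\log|t|\ge-Ce^{-\gamma N\rho(x)}$. On the vertical sides, $\log|t|\ge-CS$. This follows from \eqref{eq:t} when $|y|\ge\eta$, and then from Harnack's inequality for $\log2-\log|t|$ when $|y|\le\eta$. Seen from $0$, the vertical sides have harmonic measure at most $CS/N$, and the horizontal sides have density at most $Ce^{-|x|}$. Thus $\log|t(0)|\ge-CS^2/N$. Theorem~\ref{thm:apriori} now gives $\gamma S\le L\le CS$.

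Assumptions (a)--(c) therefore hold, and Theorem~\ref{thm:quant} applies with $m=k=0$. Since $t$ is positive on the imaginary segment, $\epsilon_-=\epsilon_++o(S^2)$. Consequently
\[
N\log t(z_\theta)=2\epsilon_+\sin\theta+o(S^2)=\sin\theta\,\big(\tfrac\pi6-(\pi-\zeta)s^2\big)+o(S^2).
\]
With the upper bound of Theorem~\ref{thm:apriori}, this shows that $f=F(z_\theta)$, which is the classical formula for the free energy. The theorem follows.\qed

\section{Proof of Theorem~\ref{thm:spectrum}}\label{sec:spectrum}

The matrix $R(\frac{i\pi}2)$ is $c$ times the permutation. After a diagonal unitary change of basis that spreads the twist along the chain, $t(\frac{i\pi}2)$ and $\se$ are the eigenvalues of $e^{2is\varphi/N}\mathsf S$ and of
\[
\mathsf H(\varphi):=-\frac Nc\sum_j\Big(e^{2i\varphi/N}\sigma_j^+\sigma_{j+1}^-+e^{-2i\varphi/N}\sigma_j^-\sigma_{j+1}^++\tfrac\Delta2\sigma^z_j\sigma^z_{j+1}\Big)+N^2\,\mathrm{const}(\alpha).
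\]
Here $\mathsf S$ is the translation and the chain is suitably oriented. Theorems~\ref{thm:apriori} and \ref{thm:quant} show that the lowest eigenvalue of $\mathsf H(0)$ is bounded, so $\mathsf H(0)=N(H_N-Ne_\Delta)/v$. Below, $(\alpha,\varphi)$ ranges over $[0,\alpha_0]\times[-1,1]$.

\subsection{Every leading eigenvalue has a label}

\begin{lemma}\label{lem:label}
Fix $E$ and $z_0\in[-1,1]\cup i(-\frac\pi2,\frac\pi2)$. For $N$ large, every joint eigenvalue with $\se\le E$ or $|t(z_0)|\ge e^{-E/N}$ has a \emph{label} $l=(m,k_+,k_-)\in\Z^3$ such that
\begin{equation}\label{eq:label}
N\log\big((-1)^mt(z)\big)=-2\pi\sum_\pm\big(h_\pm+k_\pm-\tfrac1{24}\big)e^{\pm z}+o(1)
\end{equation}
near the segment $i[-\frac\pi2,\frac\pi2]$. The error is uniform in $\alpha$, $\varphi$ and real $z_0$. The numbers $s$, $m$, $k_\pm$ are bounded, and $s^2+m^2\le C(\se+C)$.
\end{lemma}

\begin{proof}
Argue along a sequence. By continuity at fixed $N$, we may perturb the parameters so that $\alpha$ is irrational and $2\varphi\notin\zeta\Z+2\pi\Z$. By Theorem~\ref{thm:apriori}, $L$ is bounded. A zero of $t$ as in (a) would give $L^2\ge\gamma\sqrt N$, so (a) holds. The number of stray roots is bounded, so (b) holds.

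We turn to (c). If $Q$ is of order $e^{d\alpha z}$ at $+\infty$, then by \eqref{eq:TQ} the coefficient of $e^{N\alpha z}$ in $\Lambda$ is a fixed multiple of $\cos(\varphi+\zeta(\frac N2-d))$. For Bethe vectors, and hence for all eigenvalues, this coefficient is the one with $d=n$. Our choice of parameters forces $d=n$. The same holds at $-\infty$, so there are $n$ roots. If a root $\lambda$ with $\re\lambda>0$ had $Q(\lambda+i\pi)Q(\lambda-i\pi)=0$, then \eqref{eq:TQ} would make every $\lambda+i\pi j$ a root. This is impossible for irrational $\alpha$.

Theorem~\ref{thm:quant} now gives $m$ and $k_+$. From $t(\frac{i\pi}2)^N=e^{2is\varphi}$ we get $\epsilon_+-\epsilon_-\in2s\varphi+2\pi\Z+o(1)$. As $h_+-h_-=-s(m+\varphi/\pi)$, this gives $k_-$. The last bound follows from $s+|m|\le CL$ and Theorem~\ref{thm:apriori}.
\end{proof}

Evaluating \eqref{eq:label} and its derivative at $\frac{i\pi}2$ shows that, on an eigenvector with label $l$,
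\begin{equation}\label{eq:EP}
\mathsf S=(-1)^me^{-2\pi i(k_+-k_--sm)/N},\qquad \frac{\se}{2\pi}+\frac1{12}=E_l+o(1),
\end{equation}
where $E_l(\alpha,\varphi):=h_++h_-+k_++k_-$. It remains to show that $l$ occurs $p(k_+)p(k_-)$ times, where $p$ is the number of partitions, equal to $0$ on negative integers.

\subsection{Case $\Delta=0$}

For $\alpha=\frac12$, the Jordan--Wigner transformation \cite{LSM} indexes the eigenvectors by the $n$-element subsets $\mathcal J$ of $(\Z+\frac{n+1}2)/N\Z$, with
\[
\se=\frac{N^2}\pi-N\sum_{I\in\mathcal J}\cos\frac{2\pi I+2\varphi}N,\qquad\mathsf S=\exp\Big(-\frac{2\pi i}N\sum_{I\in\mathcal J}I\Big).
\]
For the block $\mathcal J=\{I_j+m\}$, the sum of cosines equals $\cos(\frac{2\varphi+2\pi m}N)\sin(\frac{\pi n}N)/\sin(\frac\pi N)$. Hence $\se=2\pi(h_++h_--\frac1{12})+o(1)$. Any $\mathcal J$ with bounded $\se$ arises in a unique way from such a block, with $m$ bounded, by moving its last elements to the right according to a partition $\mu_+$ and its first elements to the left according to a partition $\mu_-$. Each unit step adds $2\pi+o(1)$ to $\se$. So \eqref{eq:EP} holds with $k_\pm=|\mu_\pm|$, and the multiplicities are as claimed.

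\subsection{Deformation of the parameters}

Fix $s$, a sign and $j_0\in\Z$, and restrict to the subspace where $\mathsf S=\pm e^{-2\pi ij_0/N}$. It does not depend on $(\alpha,\varphi)$. By \eqref{eq:EP}, the labels occurring in it have $m$ of a given parity and $k_+-k_-=j_0+sm$. For every $\alpha$, their energies $E_l$ are pairwise distinct polynomials in $\varphi$. Let $E_1^N\le E_2^N\le\cdots$ be the eigenvalues of $\frac{\mathsf H}{2\pi}+\frac1{12}$ on this subspace.

\paragraph{Local finiteness.} By Lemma~\ref{lem:label}, the $E_j^N$ below a level $E$ stay within $o(1)$ of a finite family of functions $E_l$. Being continuous, they cannot jump between separated values. Hence the functions $\min(E_j^N,E)$ are asymptotically equicontinuous. Along a subsequence they converge uniformly, for all $j$ and $E$, and define limits $E_j$ with values in $\R\cup\{+\infty\}$.

Where it is finite, $E_j$ is locally a continuous selection among finitely many $E_l$, using labels with $s^2+m^2\le C(E_j+C)$. Since $|\partial_\alpha E_l|\le C(1+s^2+m^2)$, we obtain $|\partial_\alpha E_j|\le C(E_j+C)$ almost everywhere. By Gr\"onwall's lemma and the case $\alpha=\frac12$, all the $E_j$ are finite, and $E_j\to\infty$ uniformly as $j\to\infty$.

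\paragraph{Independence of $\varphi$.} By Theorem~\ref{thm:apriori}, $\mathsf B(\varphi):=\frac{\mathsf H(\varphi)}{2\pi}+\frac1{12}+C_0\ge1$ for $|\varphi|\le2$ and a suitable constant $C_0$. The function $\mathsf B$ is entire, with $\|\mathsf B''(\varphi)\|\le C$ for complex $|\varphi|\le3$. For real $|\varphi_0|\le1$ we deduce that
\[
0\le\mathsf B(\varphi_0\pm1)\le\mathsf B(\varphi_0)\pm\mathsf B'(\varphi_0)+C,
\]
and so $\|\mathsf B^{-1/2}\mathsf B'\mathsf B^{-1/2}\|\le C$ at $\varphi_0$. By a Neumann series, $\mathsf B(\varphi)^{-1}$ is holomorphic and bounded in a disc around $\varphi_0$, uniformly in $N$.

Fix $\alpha$, and take $J$ with $E_J<E_{J+1}$ at $\varphi_0$. The Riesz projection of $\mathsf B(\varphi)^{-1}$ on its $J$ largest eigenvalues is holomorphic in a smaller disc that does not depend on $N$. By Montel's theorem, the polynomial
\[
\prod_{j\le J}\Big(\lambda-\frac1{E_j(\alpha,\varphi)+C_0}\Big)
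\]
is analytic in $\varphi$ near $\varphi_0$. On a short interval on one side of $\varphi_0$, the finitely many relevant $E_l$ do not meet. There the polynomial equals $\prod_l(\lambda-(E_l+C_0)^{-1})^{d_l}$ for some integers $d_l\ge0$. By analyticity, this identity holds on both sides of $\varphi_0$. As $\varphi_0$ and $J$ are arbitrary, there are integers $d_l(\alpha)$ such that, for every $\varphi$, the sequence $(E_j)$ lists each $E_l$ exactly $d_l(\alpha)$ times.

\paragraph{Independence of $\alpha$.} Given $\alpha$ and $l$, choose $\varphi$ so that $E_l(\alpha,\varphi)$ differs from all the other relevant energies. By continuity of the $E_j$, the integer $d_l$ is constant near $\alpha$. Hence $d_l(\alpha)=d_l(\frac12)=p(k_+)p(k_-)$. The limit does not depend on the subsequence, so the whole sequence converges.

\medskip
Now set $\varphi=0$. Two labels with the same $s$, the same energy and the same eigenvalue of $\mathsf S$ have the same $(-1)^m$ and the same $h_\pm+k_\pm$. We may thus match the eigenvectors with the bosonic states. Part (i) is \eqref{eq:EP} together with \eqref{eq:label} at $z_\theta$, where $e^{z_\theta}=\sin\theta+i\cos\theta$. Part (ii) follows from Lemma~\ref{lem:label}, since the values of $d_++d_-$ form a discrete set.\qed

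\section{Proof of Theorem~\ref{thm:torus}}\label{sec:torus}

Let $\varphi=0$. All sums below run over the $2^N$ joint eigenvalues. For $x\in[-1,1]$ and even $N,M$, put $\mathcal Z(N,M):=\sum t(x)^M$, a sum of non-negative terms. It equals $e^{-NMF(x)}$ times the partition function of $\mathbb T_{N,M}$ with the complex weights $a(x),b(x),c$. The reflection in the diagonal preserves the three weights, so
\[
\mathcal Z(N,M)=\mathcal Z(M,N).
\]
By Theorem~\ref{thm:apriori}, $|t(x)|\le e^{C_1/N}$. By Section~\ref{sec:spectrum}, the number of eigenvalues with $|t(x)|\ge e^{-E/N}$ is at most a constant $C(E)$, uniformly in $N$, $x$ and $\alpha$. For $N\ge4$ and $N':=2\lfloor N/4\rfloor\in[\frac N3,\frac N2]$, we get
\[
\mathcal Z(N,N)\le C(E)e^{C_1}+e^{-E/2}\mathcal Z(N,N'),\qquad \mathcal Z(N,N')=\mathcal Z(N',N)\le e^{2C_1}\mathcal Z(N',N').
\]
With $E=4C_1+2$, induction shows that $\mathcal Z(N,N)$ is bounded. Consequently $\mathcal Z(N,M)\le C\exp(C_1\max(\frac MN,\frac NM))$.

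By \eqref{eq:W2}, $\frac12\int_{-1}^1\log|t(x)|\,dx\ge-CL^2/N$. Jensen's inequality then gives
\[
e^{-CL^2M/N}\le\tfrac12\int_{-1}^1t(x)^M\,dx .
\]
Summing over the eigenvalues, with $M/N$ small but bounded below, shows that $\sum e^{-\varepsilon L^2}$ is bounded in $N$ for every $\varepsilon>0$.

Now let $M/N\to r$. By Theorem~\ref{thm:apriori}, $|t(z_\theta)|^M\le C'e^{-2\varepsilon L^2}$ for some constants $C'$ and $\varepsilon>0$ depending on $r$ and $\theta$. Thus $\sum|t(z_\theta)|^{M/2}$ is bounded as well, uniformly in $\alpha\in(0,\alpha_0]$ and hence for $\alpha=0$. The eigenvalues with $|t(z_\theta)|<e^{-E/N}$ therefore contribute $O(e^{-EM/(2N)})$ to
\[
e^{-NMf}Z(\mathbb T_{N,M})=\sum t(z_\theta)^M .
\]
The others are described by Theorem~\ref{thm:spectrum}, and each bosonic state contributes $q^{d_--1/24}\,\bar q^{\,d_+-1/24}$ in the limit. Letting $E\to\infty$ and summing over the partitions gives the result.\qed

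\appendix
\section{Formulae for the different functions}\label{app}

We use the rapidity of \cite{DKKMT} divided by $\alpha$. Set $\Pi:=\pi/\alpha$, so that $\Pi-\pi\ge300\eta$, and
\begin{gather*}
\sh z:=\frac{\sinh\alpha z}\alpha,\qquad g:=\log|\sh|,\qquad\rho(z):=\frac1{2\pi\cosh z},\qquad u(z):=\int_\R g(z-x')\rho(x')\,dx',\\
\fp(x):=2\arctan\big(\tanh(\alpha x)\cot\tfrac\zeta2\big),\qquad\vartheta(x):=2\arctan\big(\tanh(\alpha x)\cot\zeta\big),\\
K(z):=\frac{\vartheta'(z)}{2\pi}=\frac{\alpha\sin2\zeta}{\pi(\cosh2\alpha z-\cos2\zeta)} .
\end{gather*}
The Fourier transforms of $\rho$, $K$ and $\fp'/2\pi$ are
\[
\frac1{2\cosh(\pi k/2)},\qquad\frac{\sinh((\Pi-2\pi)k/2)}{\sinh(\Pi k/2)},\qquad\frac{\sinh((\Pi-\pi)k/2)}{\sinh(\Pi k/2)} .
\]
Hence $1+\widehat K>0$, also for $\alpha=0$, and the continuum Bethe equation holds:
\begin{equation}\label{eq:cBE}
\fp'=2\pi\rho+\vartheta'*\rho .
\end{equation}

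\paragraph{The bulk term.} The function $F(z):=2\int_\R\rho(x'-z)\,g(x'+i\pi)\,dx'$ is even, is real on $\R$, and extends holomorphically to $|y|<\frac\pi2+10\eta$. It satisfies $\re F=\log|a|$ on $y=\frac\pi2$, and $e^{F(z)+F(z-i\pi)}=a(z)b(z-i\pi)$. Moreover,
\[
\re F(z)=\log|a(z)|+u(z-i\pi)-u(z)\qquad(0\le y\le\tfrac\pi2).
\]
Indeed, both sides are harmonic, grow at most linearly, and agree on $y=\frac\pi2$. On $y=0$, the normal derivative of the right side is $\frac12\fp'-\frac12\vartheta'*\rho-\pi\rho=0$.

Put $\omega(z):=\log|a(z)/b(z)|+u(z-i\pi)-u(z+i\pi)$. It is odd in $y$, with $\partial_y\omega=2\pi\rho$ on $\R$ by \eqref{eq:cBE}. Its normal derivative drops by $2\pi\rho$ across $y=\Pi-\pi$. Therefore, for $0\le y\le\frac\pi2+3\eta$,
\begin{equation}\label{eq:omega}
\omega(z)=\artanh\frac{\sin y}{\cosh x}-\artanh\frac{\sin\big((y+\pi-\Pi)_+\big)}{\cosh x}\ \ge\ \gamma\,y\,\rho(x).
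\end{equation}

\paragraph{The phases.} For $x>0$, let $\ell(z)$ be the branch of $\log\sh z$ that is real on $\R_+$, and
\[
\sigma(z):=-i\big[\ell(z+i\pi)-\ell(z-i\pi)\big],\qquad\sigma_0(z):=-i\big[\ell(z+\tfrac{i\pi}2)-\ell(z-\tfrac{i\pi}2)\big].
\]
Extend $\sigma$ to $x<0$ as an odd function. On the real axis $\sigma=\pi\sgn-\vartheta$, and $\sigma_0=\pi-\fp$ on $\R_+$. Integrating \eqref{eq:cBE} gives
\begin{equation}\label{eq:cBE2}
\sigma_0(x)-\sigma*\rho(x)=4\pi\int_x^\infty\rho\qquad(x>0).
\end{equation}
Finally, $\ell'(z)=\alpha+2\alpha/(e^{2\alpha z}-1)$ and $K=-\sigma'/2\pi$. Uniformly in $\alpha$, for $x>0$ with either $x\ge1$ or $|y|\le10\eta$, it follows that
\begin{equation}\label{eq:decay}
\big|\partial^j(\sigma-2\zeta)(z)\big|\le C(1+x)^{-1-j},\qquad j\le4 .
\end{equation}

\begin{thebibliography}{99}
\small
\bibitem{Aff} I.~Affleck. Universal term in the free energy at a critical point and the conformal anomaly. \emph{Phys. Rev. Lett.} 56:746, 1986.
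\bibitem{ABB} F.~C. Alcaraz, M.~N. Barber, M.~T. Batchelor. Conformal invariance, the XXZ chain and the operator content of two-dimensional critical systems. \emph{Ann. Phys.} 182:280, 1988.
\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, I.~Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454, 2026.
\bibitem{Bax} R.~J. Baxter. \emph{Exactly solved models in statistical mechanics}. Academic Press, 1982.
\bibitem{BCN} H.~W.~J. Bl\"ote, J.~L. Cardy, M.~P. Nightingale. Conformal invariance, the central charge, and universal finite-size amplitudes at criticality. \emph{Phys. Rev. Lett.} 56:742, 1986.
\bibitem{DdV} C.~Destri, H.~J. de~Vega. Unified approach to thermodynamic Bethe Ansatz and finite size corrections for lattice models and field theories. \emph{Nucl. Phys. B} 438:413, 1995.
\bibitem{DSZ} P.~Di~Francesco, H.~Saleur, J.-B. Zuber. Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models. \emph{J. Stat. Phys.} 49:57, 1987.
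\bibitem{DKKMT} H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu, T.~Tikhonovskaia. On the six-vertex model's free energy. \emph{Comm. Math. Phys.} 395:1383, 2022. arXiv:2012.11675.
\bibitem{DKLM} H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers, I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268, 2026.
\bibitem{FGK} S.~Faulmann, F.~G\"ohmann, K.~K. Kozlowski. Low-temperature spectrum of the quantum transfer matrix of the XXZ chain in the massless regime. \emph{Probab. Math. Phys.} 6:1507, 2025.
\bibitem{Ham} C.~J. Hamer. Finite-size corrections for ground states of the XXZ Heisenberg chain. \emph{J. Phys. A} 19:3335, 1986.
\bibitem{HKS} T.~Hartman, C.~A. Keller, B.~Stoica. Universal spectrum of 2d conformal field theory in the large $c$ limit. \emph{JHEP} 09:118, 2014.
\bibitem{KBP} A.~Kl\"umper, M.~T. Batchelor, P.~A. Pearce. Central charges of the 6- and 19-vertex models with twisted boundary conditions. \emph{J. Phys. A} 24:3111, 1991.
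\bibitem{KWZ} A.~Kl\"umper, T.~Wehner, J.~Zittartz. Conformal spectrum of the six-vertex model. \emph{J. Phys. A} 26:2815, 1993.
\bibitem{Koz} K.~K. Kozlowski. On condensation properties of Bethe roots associated with the XXZ chain. \emph{Comm. Math. Phys.} 357:1009, 2018.
\bibitem{LSM} E.~Lieb, T.~Schultz, D.~Mattis. Two soluble models of an antiferromagnetic chain. \emph{Ann. Phys.} 16:407, 1961.
\bibitem{OAI} OpenAI. The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$. Preprint, github.com/openai/math, 2026.
\bibitem{Str} Yu.~G. Stroganov. A new calculation method for partition functions in some lattice models. \emph{Phys. Lett. A} 74:116, 1979.
\bibitem{TV} V.~Tarasov, A.~Varchenko. Bases of Bethe vectors and difference equations with regular singular points. arXiv:q-alg/9504011, 1995.
\bibitem{WE} F.~Woynarovich, H.-P. Eckle. Finite-size corrections and numerical calculations for long spin 1/2 Heisenberg chains in the critical region. \emph{J. Phys. A} 20:L97, 1987.
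\bibitem{YY} C.~N. Yang, C.~P. Yang. One-dimensional chain of anisotropic spin-spin interactions. I. Proof of Bethe's hypothesis for ground state in a finite system. \emph{Phys. Rev.} 150:321, 1966.
\end{thebibliography}

\end{document}
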